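\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\bH}{\mathbb H}
\newcommand{\bV}{\mathbb V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\G}{\Gamma}
\newcommand{\dbar}{\bar\partial}
\newcommand{\nablabar}{\overline{\nabla}}
\newcommand{\Dhat}{\widehat\Delta}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gon}{gon}
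\DeclareMathOperator{\ord}{ord}

\newtheorem{bigtheorem}{Theorem}
\newtheorem{bigcorollary}[bigtheorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Where the Ceresa Normal Function Has Maximal Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $C$ be a smooth complex projective curve of genus $g\ge3$. Its Ceresa cycle determines a point in the intermediate jacobian of the primitive part $V$ of $H_3(\Jac C)(-1)$. As $C$ varies, these points form the {\em Ceresa normal function} $\nu$. It is a section of $J(\bV)\to\cM_g$, where $\bV=(\Lambda^3\bH/\theta\wedge\bH)(-1)$, the variation $\bH$ has fiber $H_1(C)$, and $\theta$ is the polarization.

Locally, $\nu$ can be viewed as a real analytic map $\nu_\R$ to a fixed real torus. Its derivative at $C$ is a complex linear map
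$$
\nablabar_C\nu: H^1(T_C)\to \Gr_F^{-1}V,
$$
whose rank is the {\em rank of $\nu$ at $C$}. The {\em rank of $\nu$ on} an irreducible subvariety $S$ is the rank of $\nablabar\nu$ on a general tangent space of $S$. Set
$$
\Sigma_g=\{C\in\cM_g:\rk\nablabar_C\nu<3g-3\}.
$$
This real analytic set contains the hyperelliptic locus.

Hain \cite{hain} proved that $\Sigma_g\ne\cM_g$. Gao and Zhang \cite{gz1} proved this independently. They also showed that the analytic arcs on which $\nu_\R$ is constant fill out a proper algebraic subvariety, whose complement they call the {\em ample locus}. That subvariety lies in $\Sigma_g$, but it can be much smaller. Two questions remain: at which points does the rank drop, and on which subvarieties?

Call a curve {\em Hodge generic} if its Mumford--Tate group is the full group of symplectic similitudes.

\begin{bigtheorem}\label{thm:points}
The normal function $\nu$ has rank $3g-3$ at every point of a non-empty Zariski open subset of $\cM_g$ if and only if $g\ge4$. When $g\ge 4$, all but finitely many Hodge generic points of $\Sigma_g$ lie on positive dimensional subvarieties on which $\nu$ is torsion.
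\end{bigtheorem}

In large genus we answer the second question completely, and the first up to a finite set for Hodge generic curves.

\begin{bigtheorem}\label{thm:large}
There is an integer $g_0$ such that, for every $g\ge g_0$,
\begin{enumerate}
\item $\nu$ has rank $\dim S$ on every irreducible subvariety $S$ of $\cM_g$ that is not contained in the hyperelliptic locus;
\item $\nu$ has rank $3g-3$ at all but finitely many Hodge generic non-hyperelliptic curves of genus $g$.
\end{enumerate}
\end{bigtheorem}

Part (1) makes no assumption on the dimension, the monodromy or the degenerations of $S$. Together with \cite{gz1}, it gives:

\begin{bigcorollary}\label{cor:ample}
For $g\ge g_0$ the ample locus is the complement of the hyperelliptic locus. In particular, the height of the Gross--Schoen cycle has the Northcott property on the set of all non-hyperelliptic curves of genus $g$ over $\overline\Q$.
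\end{bigcorollary}

The closest earlier results on subvarieties concern the torsion locus. Collino--Pirola \cite{cp} and Pirola--Zucconi \cite{pz} bounded the dimension of its components by roughly $2g$. Kerr and Tayou \cite{kt} showed that its positive dimensional part is not Zariski dense. Gao and Zhang \cite{gz2} expressed the rank on a subvariety in terms of its mixed Mumford--Tate group. We use their formula to reduce (1) to the case of curves.

Assertion (1) fails in genus 3 by \cite{ls}, and in genera 4 and 5 by \cite{qz}. One may hope that $g_0=6$, but our proof uses a compactness argument and gives no value for $g_0$. We also do not know whether the finite set, or the hypothesis of Hodge genericity, can be removed from (2).

\subsection{Overview}
In Part~\ref{part:inf} we differentiate Harris's harmonic volume \cite{harris} twice. The first order step is a variant of the method of adjoint forms of \cite{cp,pz}. Theorem~\ref{thm:points} is proved in Part~\ref{part:points}. As in \cite{gz1}, we use the Ax--Schanuel theorem, but we apply it to the product of $\cM_g$ with its complex conjugate.

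Theorem~\ref{thm:large} is proved in Part~\ref{part:large} by comparing two estimates for the gonality of a non-hyperelliptic family on which $\nu_\R$ is constant. The second order computation shows that the gonality is at least a fixed multiple of $g$. A height inequality and a structure theorem for correspondences show that it is $o(g)$. The height inequality adapts the variational principle of Szpiro--Ullmo--Zhang \cite{suz} to unbalanced divisors on $C\times C$ of the kind used by Vojta \cite{vojta}. Related inequalities on $C\times C$ are due to de~Jong \cite{dj} and Wilms \cite{wilms}.

\subsection{Conventions}
We fix a connected fine moduli space $M$ of curves with level structure, and we regard subsets of $\cM_g$ as subsets of $M$. The {\em monodromy group} of a variation is the identity component of the Zariski closure of its monodromy on the smooth locus. We write $K$ for the canonical bundle of $C$, and we set $B=H^0(K)$ and $A=H^1(\cO_C)$.

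A {\em null vector} is a non-zero element of $\ker\nablabar_C\nu$. A {\em null family} is a non-isotrivial smooth family of curves over a connected algebraic curve on which $\nu_\R$ is locally constant. Its gonality is that of its geometric generic fiber.

\part{Infinitesimal computations}\label{part:inf}

\section{Harmonic volume}\label{sec:harm}

Let $C_t$ be a smooth family of complex structures on the surface underlying $C=C_0$, where $t$ is real. A dot denotes $d/dt$ at $t=0$. In a local coordinate $z$ on $C$, the $(1,0)$-forms of $C_t$ are the multiples of $dz+\mu_t\,d\bar z$. Write $\mu_t=t\mu+t^2\mu'/2+\cdots$. Then $\mu$ represents the Kodaira--Spencer class $\xi$, which we also view as a symmetric map $B\to A$. If $\omega(t)$ is holomorphic on $C_t$ and $\phi$ is the $(1,0)$ part of $\dot\omega$, then
\begin{equation}\label{eqn:jets}
\dot\omega=\phi+\mu\omega,\qquad \ddot\omega^{0,1}=2\mu\phi+\mu'\omega .
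\end{equation}

Let $\cZ$ be the space of smooth complex functions on the universal covering of $C$ whose differentials descend to $C$. It is an extension of $H^1(C;\C)$ by $C^\infty(C)$.

\begin{lemma}\label{lem:I}
Suppose that $\nu_\R(t)-\nu_\R(0)=O(t^{k+1})$. There is an alternating trilinear form $I$ on $\cZ$ satisfying
\begin{equation}\label{eqn:I}
I(f,Y,Z)=\int_C f\,dY\wedge dZ\qquad\text{for }f\in C^\infty(C),
\end{equation}
and there is a choice of primitives of the holomorphic forms on $C_t$, linear in the form and smooth in $t$, with the following property. If $X_j(t)$ is the primitive of a smooth family $\omega_j(t)$ of holomorphic forms, then
\begin{equation}\label{eqn:star}
I(X_1(t),X_2(t),Z)=O(t^{k+1})\qquad\text{for all }Z\in\cZ.
\end{equation}
\end{lemma}

\begin{proof}
Let $s_t:H^1(C;\C)\to\cZ$ take a class to the primitive of its $C_t$-harmonic representative that vanishes at a base point. Since $\cZ=C^\infty(C)\oplus s_0H^1$, Stokes' theorem shows that an alternating form satisfying (\ref{eqn:I}) exists. We are free to add to it any 3-form on $H^1$.

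The functions $s_th$ are the coordinates of the Abel--Jacobi map from $C_t$ to the fixed torus $H_1(C;\R)/H_1(C;\Z)$. The integral of $h_1\wedge h_2\wedge h_3$ over the 3-chain swept out by these maps has derivative
$$
\sum_{\rm cyclic}\int_C\frac{d(s_th_1)}{dt}\,d(s_th_2)\wedge d(s_th_3)=\frac d{dt}I(s_th_1,s_th_2,s_th_3).
$$
The reflected curve makes the same contribution to the Ceresa cycle. So $\nu_\R(t)$ is, up to sign and a constant, the class of $2s_t^*I$ mod $\theta\wedge H_1$.

By hypothesis, $s_t^*I=s_0^*I+\theta\wedge\ell_t+O(t^{k+1})$ for a smooth family of linear forms $\ell_t$. By (\ref{eqn:I}), adding suitable constants to the $s_th$ removes the second term. We remove the first by changing $I$. Now write $Z=s_th+f_t$ with $f_t\in C^\infty(C)$. Since $\omega_1(t)\wedge\omega_2(t)=0$, we obtain (\ref{eqn:star}).
\end{proof}

\section{Null vectors}

\begin{proposition}\label{prop:corank}
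If $\xi$ is a null vector at a non-hyperelliptic curve $C$, then the kernel of $\xi:B\to A$ has dimension at most $1$. The pairs $(C,[\xi])$ for which it has dimension $1$ lie in an algebraic set of dimension at most $5g-6$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:I} with $k=1$. Differentiating (\ref{eqn:star}) gives
\begin{equation}\label{eqn:first}
I(X_1,\dot X_2,Z)=I(X_2,\dot X_1,Z).
\end{equation}
Thus $I(X_1,\dot X_2,\dot X_3)$ is symmetric in the indices $1,2$ and alternating in $2,3$. It therefore vanishes.

Let $0\ne\omega\in\ker\xi$. Extend it so that $\dot\omega$ is exact. Then $f=\dot X$ is a function on $C$ and $\dbar f=\mu\omega$. By the previous paragraph, $\int f\,\omega_1\wedge\mu\omega_2=0$ for all $\omega_1,\omega_2\in B$. Noether's theorem and Serre duality imply that $2\mu f=\dbar w$ for a smooth vector field $w$. The function $f^2-w\omega$ is then holomorphic, hence constant.

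Write $\mu=\dbar v$ locally. The holomorphic functions $f-v\omega$ define a section $u$ of $\cO_R$, where $R$ is the divisor of $\omega$. Up to sign, $\xi$ is the class of the polar part $u/\omega$, and we have just seen that $u^2$ is constant. After scaling $\xi$, we have $u^2=1$ or $u^2=0$. The first equation has finitely many solutions. The solutions of the second form a vector space of dimension at most $g-1$. So $(C,[\xi])$ depends on at most $(3g-3)+(g-1)+(g-2)$ parameters.

Suppose that $\dim\ker\xi\ge2$. For $\omega_1,\omega_2\in\ker\xi$, the form $f_1\omega_2-f_2\omega_1$ is holomorphic. By (\ref{eqn:first}) it is orthogonal to $H^1(C)$, so it is zero. The polar part $u/\omega$ is therefore independent of $\omega$. Let $D\neq0$ be its polar divisor, so that $\ker\xi=H^0(K-D)$.

Since $D\ne R$, the function $u$ vanishes at some point of $R$. Hence $u^2=0$, which says that $R\ge2D$. Thus $H^0(K-2D)=H^0(K-D)$, and Riemann--Roch gives $h^0(2D)\ge1+\deg D$. As $h^1(2D)\ge2$, this contradicts Clifford's theorem for a non-hyperelliptic curve.
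\end{proof}

\begin{corollary}\label{cor:count}
Suppose that $g\ge4$. Let $\Xi$ be the Zariski closure of a set of pairs $(C,[\xi])$ as above, with all the $\xi$ of the same rank. Then the rank $\rho$ of the Higgs field $\xi:\Gr_F^0V\to\Gr_F^{-1}V$ satisfies $\rho\ge\dim\Xi$.
\end{corollary}

\begin{proof}
The space $\Gr_F^0V=(A\otimes\Lambda^2B)/\theta\wedge B$ has dimension $h=g\binom g2-g$. If $\xi$ is invertible, it is the lowering operator of an action of $\mathfrak{sl}_2$ on $A\oplus B$. So $\rho=h\ge6g-7$.

Otherwise write $B=B_1\oplus\C\omega$, with $\omega\in\ker\xi$, and apply the same remark to $B_1$. The kernel of $\xi$ on $A\otimes\Lambda^2B$ is the copy of $S^2B_1$ in $\omega\wedge(\xi B_1\otimes B_1)$, and it contains $\theta\wedge\omega$. So $\rho=h-\binom g2+1\ge5g-6$.
\end{proof}

\section{The second order condition}

\begin{proposition}\label{prop:second}
Let $C$ be a very general fiber of a non-hyperelliptic null family of genus $g\ge5$. There is a subspace $B'\subseteq B$ of codimension at most $1$ that maps $C$ birationally onto its image. There are also smooth $(1,0)$-forms $\phi_\omega$ and smooth functions $m_\omega$, linear in $\omega\in B'$, whose local coefficients satisfy
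\begin{equation}\label{eqn:second}
\partial_{\bar z}\phi_\omega=\partial_z(\mu\omega),\qquad \partial_{\bar z}m_\omega=2\mu\phi_\omega+\mu'\omega,
\end{equation}
and such that the trilinear form $\int_C m_{\omega_3}\,\omega_1\wedge\mu\omega_2$ on $B'$ is symmetric.
\end{proposition}

\begin{proof}
Choose a real arc in the base and apply Lemma~\ref{lem:I} with $k=2$. Let $B'$ consist of the forms that have an extension $\omega(t)$ with $\ddot\omega$ exact. Changing the extension changes the class of $\ddot\omega$ by an arbitrary element of the preimage of $\xi B$ in $H^1(C)$. So $B'$ has codimension at most 1, by Proposition~\ref{prop:corank}.

Choose such extensions linearly and set $m_\omega=\ddot X\in C^\infty(C)$. Then (\ref{eqn:second}) follows from (\ref{eqn:jets}) and $d\dot\omega=0$. Denote the trilinear form by $T_{12;3}$. It is symmetric in $1,2$. Differentiating (\ref{eqn:star}) twice, with $Z=\dot X_3$, gives
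$$
T_{23;1}-T_{13;2}=-2I(\dot X_1,\dot X_2,\dot X_3).
$$
The cyclic sum of the left side is zero, while the right side is invariant under cyclic permutations. So both sides vanish and $T$ is symmetric.

Suppose that $B'$ is not birational. Then it is a hyperplane and, since $g\ge5$, it defines a map of degree 2. The covering involution multiplies all elements of $B'$ by the same rational function. This function is constant, because $B'$ has at most one base point. So $B'$ is an eigenspace, and the other eigenspace is a line $\C\omega$.

As $C$ is very general, the involution extends to nearby fibers, and $\omega$ lies in a subvariation of rank 2. Either this subvariation is constant, or it is spanned at a general point by $\omega$ and $\dot\omega$. In both cases $\omega\in B'$, a contradiction.
\end{proof}

\part{The degeneracy locus}\label{part:points}

In this part we show that a positive dimensional set of null vectors forces algebraic relations among periods. When $g\ge4$ there are too many of them.

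\section{Complexification}\label{sec:cx}

Suppose that $Y$ is a smooth irreducible variety carrying an admissible, graded polarizable variation of integral mixed Hodge structure with monodromy group $G$. Let $\Pi$ be the matrix that expresses an algebraic frame in terms of a flat one. The Zariski closure $P$ of its graph is a principal bundle over $Y$ of relative dimension $\dim G$. We use the Ax--Schanuel theorem in the following form \cite{bt}; see also \cite{bcfn}.
\begin{quote}
If a connected, locally closed complex submanifold of $Y$ has positive dimension and is Zariski dense, then the Zariski closure of the graph of $\Pi$ over it has dimension greater than $\dim G$.
\end{quote}

Let $\bE$ be the extension of $\Z$ by $\bV$ that corresponds to $\nu$. Let $e_\Z$ be a flat integral lift of $1$, let $e_F$ be a local algebraic lift in $F^0$, and let $e$ be the unique real lift in $F^0$. Then $\nu_\R=e_\Z-e$, and $e=e_F+\psi$ with $\psi\in F^0V$. So a non-zero vector $\xi$ is null exactly when
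\begin{equation}\label{eqn:null}
\nabla_\xi e_F+\xi\cdot\psi=0\quad\text{in }\Gr_F^{-1}V.
\end{equation}

The complex conjugate variety $M'$ of $M$ carries the variation $\bE'$ with the same local system as $\bE$ and the conjugate Hodge filtration. We mark its data with a prime. The diagonal is a totally real submanifold of $M\times M'$. Near it, $e$ extends holomorphically as the unique lift of 1 in $F^0\cap F'^0$. Set $p=e_\Z-e_F$ and $p'=e_\Z-e'_F$. Then
\begin{equation}\label{eqn:psi}
p-p'=\psi-\psi'\in F^0V\oplus F'^0V=V_\C.
\end{equation}

Let $\Omega$ be a small connected real analytic submanifold of $M$, and let $S$ be its Zariski closure. Let $\Omega_\C\subset M\times M'$ be its complexification, and let $Y$ be the Zariski closure of $\Omega_\C$. We pass freely to Zariski open subsets of $Y$ and shrink $\Omega$ accordingly. Form $G$ and $P$ for $\bE\oplus\bE'$ on $Y$, and form $G_0$ and $P_0$ for $\bV\oplus\bV'$.

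The kernel $U$ of $G\to G_0$ is a Hodge substructure of $V\oplus V'$ at every point \cite{andre}. The map $P\to P_0$ is a principal $U$-bundle, and $U$ acts by translating $(p,p')$.

Suppose that $\bH$ has monodromy group $\Sp_g$ on $S$ and that $\nu$ is not torsion on $S$. Then $V$ is irreducible, and the theorem of the fixed part implies that $U$ surjects onto both $V$ and $V'$ \cite[\S2]{kt}.

\begin{proposition}\label{prop:cell}
Suppose that $g\ge4$, that $\dim\Omega>0$, and that $\Omega$ consists of non-hyperelliptic points of $\Sigma_g$. If $\bH$ has monodromy group $\Sp_g$ on $S$, then $\nu$ is torsion on $S$.
\end{proposition}

\begin{proof}
Suppose not. After shrinking $\Omega$, choose a real analytic field $\xi$ of null vectors of constant rank along it. Define $\Xi$ and $\rho$ as in Corollary~\ref{cor:count}. Both $\xi$ and its conjugate $\xi'$ extend holomorphically to $\Omega_\C$, where (\ref{eqn:null}) and its conjugate continue to hold. By (\ref{eqn:psi}), these are affine linear equations for $(p,p')$. Their coefficients are algebraic functions of $\xi$, $\xi'$ and the point of $P_0$. By Goursat's lemma there are two cases.

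In the first case, $G_0=\Sp_g\times\Sp_g$. Then $U=V\oplus V'$. At a point of $\Omega$, the two equations involve the components of $p-p'$ of types $(0,-1)$ and $(-1,0)$ respectively. Together they have rank $2\rho$ on $U$. So the Zariski closure of the graph of $\Pi$ over $\Omega_\C$ has dimension at most
$$
2\dim\Xi+\dim G_0+\dim U-2\rho\le\dim G.
$$

In the second case, the first projection $G_0\to\Sp_g$ has finite kernel. Then $\bH'$ has finite monodromy on the fibers of $Y\to M$, so these fibers are finite by the Torelli theorem. At a point of $\Omega$, each $u\in V^{0,-1}$ lifts to an element $(u,u')\in U$ of type $(0,-1)$. This means that $u'\in V^{-1,0}$, so the $(0,-1)$ component of $u-u'$ is $u$. Hence (\ref{eqn:null}) alone has rank $\rho$ on $U$, and the dimension is at most
$$
\dim\Xi+\dim G_0+\dim U-\rho\le\dim G.
$$

Both bounds contradict the Ax--Schanuel theorem.
\end{proof}

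\section{Proof of Theorem~\ref{thm:points}}

The period map of $\bE$ is definable in $\R_{\rm an,exp}$ \cite{bbkt}, and $\nu_\R$ is a semi-algebraic function of it \cite[\S\S2--3]{gz2}. So the non-hyperelliptic part of $\Sigma_g$ is definable. It is therefore a finite union of connected real analytic cells \cite{vdm}.

\subsection{Genus at least 4}
Since $\nu$ is not torsion on $M$, Proposition~\ref{prop:cell} shows that no cell is Zariski dense. If a cell of positive dimension contains a Hodge generic point, then the monodromy group of $\bH$ on its Zariski closure $S$ is a non-trivial normal subgroup of $\Sp_g$ \cite{andre}. It is thus $\Sp_g$, and so $\nu$ is torsion on $S$. The remaining Hodge generic points are cells of dimension 0 or lie on the hyperelliptic locus, where $\nu$ is torsion.

\subsection{Genus 3}
Off the hyperelliptic locus, $\nablabar\nu$ maps $S^2A$ to $S^2B\otimes\det A$. Its determinant is therefore a section of $(\det B)^2$. Let $\cQ\subset\C^{15}$ be the space of smooth ternary quartic forms. Poincar\'e residues trivialize $\det B$ on $\cQ$ by a section that is homogeneous of degree $-3$. So $\det\nablabar\nu$ becomes a function $\cQ\to\C$ that is homogeneous of degree 6.

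The discriminant is irreducible of degree 27. Hence an orbit of $S^1$ is 27 times a generator of $H_1(\cQ;\Z)\cong\Z$. Removing a closed analytic subset of real codimension at least 3 does not change $H_1$, and 27 does not divide 6. So the zero set of our function has real codimension at most 2.

Suppose that $\Sigma_3$ is not Zariski dense. Then it contains an open subset $\Omega$ of a non-hyperelliptic divisor $S$. Proper weakly special subvarieties of $\mathcal A_3$ have dimension at most 4, so the monodromy group on $S$ is $\Sp_3$. Each tangent space of $S$ contains a tensor of rank 1, so $\nu$ is not torsion on $S$, by Proposition~\ref{prop:corank}.

In this situation $\Omega_\C$ is open in $Y=S\times S'$ and $U=V\oplus V'$. The graph of $\Pi$ over $\Omega_\C$ is Zariski dense in $P$. It follows that, at a general point of $S$, equation (\ref{eqn:null}) has a non-zero solution for every $\psi$. Letting $\psi$ tend to infinity, we see that $\xi\mapsto\xi\cdot\psi$ is singular for every $\psi\in\Gr_F^0V\cong S^2A\otimes\det B$.

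Up to a scalar, this pairing is the polarization of the adjugate of a symmetric $3\times3$ matrix. When $\psi$ is the identity matrix it is $\xi\mapsto(\operatorname{tr}\xi)1-\xi$, which is invertible. This contradiction completes the proof.\qed

\part{Large genus}\label{part:large}

In this part we bound the gonality of a null family from below and from above. Asymptotic notation refers to a sequence of curves with $g\to\infty$, and we pass to subsequences without comment.

\section{A lower bound for the gonality}

\begin{proposition}\label{prop:lower}
There is an $\eta>0$ such that every non-hyperelliptic null family of genus $g$ has gonality at least $\eta g$.
\end{proposition}

Suppose that this is false. Then there is a sequence of curves $C$ as in Proposition~\ref{prop:second} with maps $x:C\to\P^1$ of degree $d=o(g)$. Let $D$ be the polar divisor of $x$.

\subsection{A bundle of binary cubics}
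Let $0\to\cO\to E\to K\to0$ be the extension defined by $\xi$. A holomorphic section of $S^jE\otimes L$ can be written as a polynomial $\sum_{i\le j}s_ip^i/i!$, where $s_i$ is a smooth section of $K^i\otimes L$, $s_{j+1}=0$, and $\dbar s_i=\mu s_{i+1}$. Set
$$
\cU=S^2E\otimes K^{-1}\ \subset\ \cS=S^3E\otimes K^{-1}.
$$
By Proposition~\ref{prop:corank}, $h^0(E)\le2$. So every line subbundle of $E$ has degree at most $g+1$. In characteristic 0, maximal slopes add under tensor products. Hence
\begin{equation}\label{eqn:slopes}
\mu_{\max}(\cU)\le4,\qquad\mu_{\max}(\cS)\le g+5.
\end{equation}

\begin{lemma}\label{lem:cubics}
There is a subspace $L\subseteq B$ of codimension $O(d)$ and a linear map $s:L\to H^0(\cS(D))$ such that $s(\omega)$ has top coefficient $s_3=2\omega\,dx$.
\end{lemma}

\begin{proof}
The space $B''=\{\omega\in B':x\omega\in B'\}$ has codimension $O(d)$ in $B$. For $\omega\in B''$, set
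$$
s_1=m_{x\omega}-xm_\omega,\qquad s_2=2(\phi_{x\omega}-x\phi_\omega),\qquad s_3=2\omega\,dx.
$$
By (\ref{eqn:second}), $\dbar s_1=\mu s_2$ and $\dbar s_2=\mu s_3$. The obstruction to finding $s_0$ is the class of $\mu s_1$ in $H^1(K^{-1}(D))=H^0(2K-D)^\vee$. The symmetry in Proposition~\ref{prop:second} shows that this class annihilates the span $B'B''$ of products. So it suffices to prove that
\begin{equation}\label{eqn:span}
\dim B'B''\ge2\dim B''+g-4.
\end{equation}

Let $\omega\in B'$ be general, and let $R$ be the set of its zeros other than base points. Then $|R|\ge2g-3$, and a form that vanishes on $R$ is a multiple of $\omega$. Choose $R_1\subset R$ consisting of $\dim B''-1$ points that impose independent conditions on $B''$. Choose a further set $R_2\subset R$ of $g-3$ points.

Since $B'$ is birational, the general position theorem says that any $g-2$ points of $R$ impose independent conditions on $B'$. Also, $B''$ has no base point in $R$. So $B'B''$ surjects onto the functions on $R_2$. Moreover, some element of $B'$ vanishes on $R_2$ and nowhere on $R_1$. Hence $B'B''$ surjects onto the functions on $R_1\cup R_2$. The kernel contains $\omega B''$, which gives (\ref{eqn:span}).
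\end{proof}

\subsection{Proof of Proposition~\ref{prop:lower}}
Consider the subspaces of the generic fiber of $\cU$ spanned by $H^0(\cU(aD))$, for $a=\lceil(g/d)^{i/6}\rceil$ and $1\le i\le5$. Two consecutive ones agree. So there are integers $a<b$, with $a=o(b)$ and $bd=o(g)$, for which the spans are the same space $U$.

The second transvectant is a pairing $\cS\otimes\cU\to E$. A cubic and a quadratic are {\em apolar} if they pair to zero. Let $L'\subseteq L$ consist of those $\omega$ for which $s(\omega)$ is apolar to $U$. Since $U$ is spanned by at most three sections of $\cU(aD)$, and $h^0(E((a+1)D))=O(ad)$, the space $L'$ has codimension $O(ad)$ in $B$.

Let $\cG\subseteq x_*\cS(D)$ be the $\cO_{\P^1}$-submodule generated by $s(L')$. The map $s\mapsto s_3/dx$ gives an exact sequence
$$
0\to\cK\to\cG\to x_*K\to\cQ\to0,\qquad \cK\subseteq x_*\cU(D).
$$

We claim that $H^0(\cK(b-1))=0$. A non-zero section $\Phi$ would lie in $U$. As a quadratic, it would then be apolar to the cubic obtained by multiplying it by the section $1$ of $E$. The cubics apolar to a product $\ell_1\ell_2$ of distinct linear forms are spanned by $\ell_1^3$ and $\ell_2^3$, and no non-zero one is divisible by $\ell_1\ell_2$. So $\Phi$ is a multiple of a square. The cubics apolar to it are then those divisible by it. By (\ref{eqn:slopes}), $\Phi$ has at most $bd+4$ zeros. Division by $\Phi$ thus embeds $L'$ in $H^0(E(D'))$, where $D'$ is effective of degree $o(g)$. This is impossible, and the claim follows.

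Both $\cG$ and its image in $x_*K$ are globally generated, so neither has $H^1$. Therefore
$$
h^1(\cK)+h^0(\cQ)=\dim\operatorname{coker}\big(H^0(\cG)\to B\big)=O(ad).
$$
By the claim, each line bundle summand of $\cK$ contributes at least $b-1$ to $h^1(\cK)$. So $\rk\cK=o(d)$. Consequently, for $0\le j\le2g/d$,
\begin{equation}\label{eqn:compare}
h^0(K-jD)\le h^0(\cG(-j))+h^1(\cK(-j))+h^0(\cQ(-j))=h^0(\cG(-j))+o(g).
\end{equation}

Let $j_1$ be the least integer with $(j_1-1)d>g+5$. By (\ref{eqn:slopes}), $H^0(\cG(-j_1))=0$. So (\ref{eqn:compare}) and Riemann--Roch give $h^0(j_1D)=o(g)$.

Now take $j=\lfloor0.9\,g/d\rfloor$. Then (\ref{eqn:compare}) gives $h^0(\cG(-j))\ge0.1\,g-o(g)$. Let $\cG'$ be the sum of the summands of $\cG$ of degree at least $j$. Each of them contributes at most $j_1-j$ to $h^0(\cG(-j))$, and at least $j$ to $h^0(\cG')$. Hence
$$
h^0(\cG')\ge0.9\,g-o(g).
$$

Let $\cF$ be the image of $x^*\cG'$ in $\cS(D)$, and let $r\le4$ be its rank. Since $\cF(-jD)$ is globally generated, $\cF$ contains $\cO(jD)^{\oplus r}$. By (\ref{eqn:slopes}), the quotient has length at most $r(g+5+d-jd)$. So
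$$
h^0(\cG')\le h^0(\cF)\le4h^0(jD)+0.4\,g+o(g)=0.4\,g+o(g).
$$
This is a contradiction.\qed

\section{Correspondences with many fixed points}

Let $F_1,F_2$ be the classes of the fibers of the two projections of $C\times C$, let $\Delta$ be the diagonal, and set $\delta=\Delta-F_1-F_2$. It is well known that highly ramified maps of small degree obstruct the nefness of classes $aF_1+bF_2-\delta$ \cite{kouvidakis}. We need a converse.

\begin{proposition}\label{prop:maps}
For each $k\ge1$ there are $\epsilon>0$ and integers $d_0,g_1$ with the following property. If $g\ge g_1$ and $2kF_1+(g/k)F_2-\delta$ is not nef, then there is a morphism of curves $C\to C'$ of degree at most $d_0$ whose ramification divisor has degree at least $\epsilon(2g-2)$.
\end{proposition}

It suffices to show that every sequence of such curves with $g\to\infty$ has a subsequence admitting maps of bounded degree with ramification $\gg g$.

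\subsection{A correspondence of bounded degree}
For an irreducible curve $\G\subset C\times C$ that is not a fiber, set $e_i=F_i\cdot\G$. Adjunction and the Riemann--Hurwitz formula give the first of the inequalities
\begin{equation}\label{eqn:cs}
-\G^2\le2g\min(e_1,e_2),\qquad(\delta\cdot\G)^2\le2g(2e_1e_2-\G^2).
\end{equation}
The second is the Hodge index theorem.

By hypothesis, some $\G$ has $\delta\cdot\G>2ke_1+(g/k)e_2$. Then (\ref{eqn:cs}) gives $4k^2e_1^2+(g/k)^2e_2^2<4g^2e_2$. So $e_2<4k^2$ and $e_1<g$. If $e_1\le4e_2$, both degrees are bounded.

If $e_1>4e_2$, consider the effective correspondence $\G^t\circ\G-e_1\Delta$. Its two degrees are at most $e_1e_2$, and its product with $\delta$ is $\G^2-2e_1e_2+2ge_1\ge ge_1$. So one of its components $\G'$ satisfies $\delta\cdot\G'\ge g(e_1'+e_2')/8k^2$. By (\ref{eqn:cs}), the degrees of $\G'$ are bounded.

In either case we obtain a curve $\G\ne\Delta$ of bounded degrees with $\G\cdot\Delta\gg g$.

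\begin{lemma}\label{lem:good}
There is a smooth irreducible curve $\G$ with distinct maps $p_1,p_2:\G\to C$ of the same bounded degree $e$ such that $\sum m_q\gg g$. Here $q$ runs over the points at which $p_1$ and $p_2$ have the same value and the same ramification index $a_q$, and $m_q=\ord_q(p_1-p_2)$.
\end{lemma}

\begin{proof}
Normalize the curve just found. Suppose that the ramification indices of the two projections differ at only $o(g)$ points. Then the degrees are equal by Riemann--Hurwitz, and those points contribute $o(g)$ to $\G\cdot\Delta$. So we are done.

Otherwise we may assume that there are $\gg g$ points at which the index $a$ of $p_1$ is less than the index $b$ of $p_2$. Near such a point write $p_2=s^b$. The branch $(s,e^{2\pi i/b}s)$ gives a point of the normalization of $\G\times_{p_2}\G$. The two maps to $C$ induced by $p_1$ have the same value and the same index there. They are distinct near this point because $b\nmid a$, and they have equal degrees on every component. Take a component that contains $\gg g$ of these points.
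\end{proof}

\subsection{A Bochner inequality}
Let $L$ be an algebraic closure of $\C(C)$. Form a graph whose vertices are the non-constant points of $C(L)$ and whose edges are the non-constant points $y$ of $\G(L)$. The edge $y$ joins $p_1y$ to $p_2y$, and every vertex has valence $2e$. Let $\mathsf G$ be the component of the tautological point.

Any finite set of vertices and edges of $\mathsf G$ is defined over a finite covering $Z\to C$. The vertices are then maps $Z\to C$ of degree $[Z:C]$, and the edges are maps $Z\to\G$ of degree $[Z:C]/e$. A finitely supported real function on the vertices is thus a divisor on $Z\times C$. One on the edges is a divisor on $Z\times\G$. In both cases set
$$
\cE(f,f')=-\frac{f\cdot f'}{(2g-2)[Z:C]},\qquad\cE(f)=\cE(f,f).
$$
This does not depend on $Z$, and its off-diagonal entries are non-positive. On vertices the diagonal entries are 1. This and the Hodge index theorem give
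\begin{equation}\label{eqn:bounds}
\cE(f)+\cE(|f|)\le2\|f\|^2,\qquad\cE(f)\ge-\frac{(\sum f)^2}{g-1},
\end{equation}
where $\|\cdot\|$ is the $\ell^2$ norm. Set $df=p_1^*f-p_2^*f$, and let $\Lambda=d^*d$ be the Laplacian of $\mathsf G$. By the projection formula,
\begin{equation}\label{eqn:commute}
\cE(df,df')=\cE(f,\Lambda f').
\end{equation}

\begin{lemma}\label{lem:bochner}
There is a constant $c>0$, independent of $g$, such that $\cE(df)\ge\cE(\tilde f)+c\|\tilde f\|^2$ for all $f$. Here $\tilde f(z)=\big(\sum_{p_1y=z}df(y)^2\big)^{1/2}$.
\end{lemma}

\begin{proof}
Put $F=df$. By the projection formula, the block of the matrix $\cE(y,y')$ with $p_1y=z$ and $p_1y'=z'$ has all its row and column sums equal to $\cE(z,z')$. The Cauchy--Schwarz inequality, applied to each block, gives $\cE(|F|)\ge\cE(\tilde f)$. It remains to bound $\cE(F)-\cE(|F|)$ from below.

Take $Z$ so large that all edges meeting the support of $f$ are defined over it. For $w\in Z$ and $r>0$, partition these edges into {\em disks}: two edges lie in the same disk if their graphs meet over $w$ with multiplicity at least $r$. Then
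$$
(2g-2)[Z:C]\big(\cE(F)-\cE(|F|)\big)=\sum_w\int_0^\infty\sum_{\text{disks }\mathsf d}\Big[\Big(\sum_{\mathsf d}|F|\Big)^2-\Big(\sum_{\mathsf d}F\Big)^2\Big]dr.
$$
Each bracket is non-negative. It is at least $\sum_{\mathsf d}F^2$ when $\sum_{\mathsf d}F=0$. This happens whenever $p_1$ and $p_2$ map the corresponding $w$-adic disk onto the same disk with the same degree.

Suppose that $y(w)=q$ is one of the points of Lemma~\ref{lem:good}. Let $s$ be a coordinate at $q$, and set $v=\ord_w s(y)$. If $r\le v$, both maps take the disk containing $y$ onto the disk $\{\ord\ge a_qr\}$, with degree $a_q$. If $v<r\le(m_q-a_q+1)v$, they take it bijectively onto the disks of order $r+(a_q-1)v\le m_qv$ about $p_1y$ and $p_2y$. These two disks coincide.

For fixed $y$ and $q$, the sum of $v$ over all such $w$ is $[Z:C]/e$. Since $m_q-a_q+1\ge m_q/e$, we conclude that
$$
\cE(F)-\cE(|F|)\ge\frac{\sum m_q}{(2g-2)e^2}\,\|F\|^2.
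$$
Finally, $\|F\|=\|\tilde f\|$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:maps}}
Suppose that the number of vertices of $\mathsf G$ is infinite or tends to infinity. Along a subsequence, the rooted graphs converge on every ball to an infinite connected graph. By (\ref{eqn:bounds}), we may assume that the entries of $\cE$ converge as well. The limit is the form of a bounded self-adjoint operator $T$ on $\ell^2$, and $T$ commutes with $\Lambda$ by (\ref{eqn:commute}).

Let $\lambda$ be the bottom of the spectrum of $T$. Lemma~\ref{lem:bochner} gives $T\Lambda\ge(\lambda+c)\Lambda$. Since the graph is infinite and connected, $\Lambda^{1/2}$ has dense image. So $T\ge\lambda+c$, which is absurd.

Thus $\mathsf G$ has a bounded number $d$ of vertices. The group $\operatorname{Aut}(L/\C)$ acts on the whole graph, transitively on its vertices. So the map that assigns to a vertex the sum of the vertices in its component comes from a morphism $C\to\operatorname{Sym}^dC$. Let $C'$ be the normalization of its image. The map $\pi:C\to C'$ has degree $d$ and satisfies $\pi p_1=\pi p_2$. Its ramification divisor has degree
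$$
(C\times_{C'}C-\Delta)\cdot\Delta\ge\frac1e\sum m_q\gg g.
$$
This completes the proof.\qed

\section{A height inequality}

\begin{proposition}\label{prop:height}
Set $k=200$. If $C$ is the geometric generic fiber of a null family of sufficiently large genus, then $2kF_1+(g/k)F_2-\delta$ is not nef.
\end{proposition}

\subsection{Admissible intersection numbers}
After a base change, the family has a minimal regular semistable model $\pi:X\to\bar S$ over a projective curve. Let $\omega$ be its relative dualizing sheaf, and set $n=2g-2$. We use Zhang's admissible metrics \cite{zhang93,zhang10}; see \cite{lsw} for an account over function fields.

For $v\in\bar S$, let $\mu_v$, $K_v$ and $g_v$ be the admissible measure, the canonical divisor and the Green function of the reduction graph. Set
$$
u=n\sum_v\int g_v(x,x)\,d\mu_v,\qquad u'=\sum_v\int g_v(x,x)\,\delta_{K_v}\ge0.
$$
The admissible dualizing sheaf $\omega_a=\omega-\sum_vg_v(x,x)$ is nef. With $W=\omega_a^2$, we have
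$$
\omega\cdot\omega_a=W+u,\qquad\omega^2=W+u+u'.
$$
Since $(\omega-\omega_a)^2\le0$, we have $u'\le u$.

Zhang's invariant $\varphi$ is defined by $4\varphi=(10g+2)u/n-u'-\ell$, where $\ell$ is the total number of nodes. Cinkir's inequality \cite[Thm.~2.11]{cinkir} implies that $\ell\le30\varphi$ for $g\ge4$. Hence
\begin{equation}\label{eqn:u}
0\le u'\le u\le9\varphi .
\end{equation}
The height of the Gross--Schoen cycle is $\frac{2g+1}{2g-2}W-\varphi$ \cite{zhang10}. By \cite[Thm.~D]{djs}, it is a multiple of the integral of the Hain--Reed form. That form is the pullback along $\nu_\R$ of a translation invariant 2-form, so it vanishes on a null family. Thus
\begin{equation}\label{eqn:W}
0\le W\le\varphi .
\end{equation}
Moreover $\varphi>0$, since $\omega^2>0$ for a non-isotrivial family.

Let $p_1:Y\to X$ be Knudsen's stabilization of $X\times_{\bar S}X\to X$. It inserts a rational curve wherever the diagonal passes through a node, so that the diagonal becomes a section $D$ in the smooth locus of $p_1$. The admissible diagonal bundle is $\Dhat=D+G$, where $G=\sum_vg_v(x,y)$. Its restriction to $\Delta$ is $-\omega_a$, and that of $D$ is $-\omega$.

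Set $N_i=p_i^*\omega_a/n$. We use two standard facts \cite{dj,wilms,lsw}. First, $N_i^3=0$ and
\begin{equation}\label{eqn:numbers}
N_1^2N_2=N_1N_2^2=\Dhat N_iN_j=\frac W{n^2},\qquad\Dhat^2N_i=-\frac Wn,\qquad\Dhat^3=W-\varphi.
\end{equation}
Second, for each integer $m\ge1$, the bundle
\begin{equation}\label{eqn:theta}
(gm+1)N_1+(g/m+1)N_2-\Dhat
\end{equation}
is a uniform limit of models that are nef on the fibers over $\bar S$. Indeed, up to a constant, it is a positive multiple of the pullback of the canonically metrized theta bundle along $(x,y)\mapsto n(mx+y)-(m+1)K$.

\begin{lemma}\label{lem:restrict}
If $L$ and $L'$ are among $\Dhat,D,N_1,N_2$, then $D\cdot L\cdot L'=L|_\Delta\cdot L'|_\Delta$.
\end{lemma}

\begin{proof}
Since $D$ is a section of $p_1$, the formula holds for sums of line bundles on $Y$ and pullbacks of adelic bundles along $p_1$. The Green function of $D$ at $v$ vanishes unless $x$ and $y$ have the same image in the reduction graph. So each of our bundles differs from such a sum by a continuous function $h$ that vanishes wherever that Green function is positive. By truncating model approximations, we can write $h$ as a uniform limit of model functions whose divisors are disjoint from the pullback of $D$. Hence $D\cdot h\cdot L''=0$ for every integrable $L''$.
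\end{proof}

Set $t=1/16$ and $Z=\Dhat+tG$. Lemma~\ref{lem:restrict} and (\ref{eqn:numbers}) give
\begin{gather}
ZN_iN_j=W/n^2,\qquad Z^2N_i=-(W+t^2u)/n,\label{eqn:Z}\\
\Dhat^2G=-\varphi,\qquad\Dhat G^2=u-\varphi,\qquad G^3=2u-u'-\varphi.\notag
\end{gather}
With (\ref{eqn:u}) and (\ref{eqn:W}), these imply that
\begin{equation}\label{eqn:gain}
-Z^3\ge(3t-24t^2-17t^3)\varphi\ge\varphi/12.
\end{equation}

\subsection{The inequality}
The next lemma is a form of Zhang's inequality for the essential minimum. The metric is semipositive only along the fibers of $p_1$, but this is enough.

\begin{lemma}\label{lem:minimum}
Let $\bar P=\alpha N_1+\beta N_2-Z$, where $\alpha,\beta\in\Q$ and $\beta\ge2$. If the underlying class $P$ on $C\times C$ is ample, then $\bar P^3\le3(P^2)\,\bar PN_1N_2$.
\end{lemma}

\begin{proof}
Subtracting $c$ times a fiber over $\bar S$ lowers $\bar P^3$ by $3cP^2$ and lowers $\bar PN_1N_2$ by $c$. So it suffices to show that, after any such rational shift, $\bar P^3>0$ implies $\bar PN_1N_2\ge0$.

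We have $-Z=tD-(1+t)\Dhat$. For large $m$, the bundle $\bar P$ is therefore the sum of $1+t$ times (\ref{eqn:theta}), a non-negative multiple of $N_2$, the divisor $tD$, and a pullback along $p_1$. The section $D$ is $p_1$-nef. So we can approximate $\bar P$, together with its intersection numbers, by $\Q$-line bundles $\cP$ on smooth projective models $p_1:Y'\to X'$ that are $p_1$-nef. After adding a small ample class, we may assume that $\cP$ is $p_1$-ample. It is also ample on the generic fiber over $\bar S$.

Let $j$ be large and divisible. Then $R^ip_{1*}(j\cP)=0$ for $i>0$, and $R^1\pi_*p_{1*}(j\cP)$ is a torsion sheaf on $\bar S$. The Leray spectral sequences show that $H^2(Y',j\cP)=0$. Hence $h^0(j\cP)\ge\chi(j\cP)>0$, by Riemann--Roch. As $N_1$ and $N_2$ are nef, $\cP N_1N_2\ge0$. Now pass to the limit.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:height}]
Suppose that the class is nef. Then Lemma~\ref{lem:minimum} applies with $\alpha=2k+2$ and $\beta=g/k+2$. For large $g$ we have $\alpha+\beta\le n/k$ and $P^2\le2n$. By (\ref{eqn:u}), (\ref{eqn:W}) and (\ref{eqn:Z}),
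$$
\bar P^3\ge-Z^3-\frac{3W}{k^2}-\frac{3(W+t^2u)}k\ge-Z^3-\frac{9\varphi}k,
$$
while
$$
3(P^2)\,\bar PN_1N_2=3(P^2)(\alpha+\beta-1)\frac W{n^2}\le\frac{6\varphi}k.
$$
So $-Z^3\le15\varphi/200$. Since $\varphi>0$, this contradicts (\ref{eqn:gain}).
\end{proof}

\section{Proof of Theorem~\ref{thm:large}}

\begin{proposition}\label{prop:curves}
Every null family of sufficiently large genus is hyperelliptic.
\end{proposition}

\begin{proof}
Let $\gamma$ be the upper limit of $\gon/(g-1)$ over all null families, as $g\to\infty$. It is finite. By Proposition~\ref{prop:lower}, it suffices to show that $\gamma=0$.

Suppose that $\gamma>0$, and choose a sequence of null families that realizes it. We may assume that they are not hyperelliptic. The geometric generic fibers $C$ are defined over fields isomorphic to $\C$. Propositions~\ref{prop:height} and~\ref{prop:maps} therefore give maps $C\to C'$ of degree $d\le d_0$ with
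$$
d(g'-1)\le(1-\epsilon)(g-1),
$$
where $g'$ is the genus of $C'$. Since $\gon C\le d\gon C'$, we have $g'\to\infty$.

Spread these maps out, after a base change. The family $C'$ is not isotrivial, for otherwise the pullbacks of its holomorphic forms would lie in $\ker\xi$, contrary to Proposition~\ref{prop:corank}. Push-forward takes the Ceresa cycle of $C$ to $d$ times that of $C'$, and it takes $\theta$ to $d\theta'$. So $C'$ is again a null family. But
$$
\frac{\gon C}{g-1}\le(1-\epsilon)\frac{\gon C'}{g'-1}.
$$
This gives $\gamma\le(1-\epsilon)\gamma$, a contradiction.
\end{proof}

Choose $g_0\ge4$ so that Proposition~\ref{prop:curves} holds for all $g\ge g_0$. Suppose that (1) fails for such a $g$. Let $S\subset M$ be a smooth, locally closed counterexample of minimal dimension that is disjoint from the hyperelliptic locus. Let $r<\dim S$ be the rank of $\nu$ on $S$.

The rank formula of Gao and Zhang \cite{gz2} provides a normal subgroup $N$ of the generic Mumford--Tate group of $\bE|_S$ such that
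$$
r=\dim\Phi_N(S)+\tfrac12\dim V_1.
$$
Here $\Phi_N$ is the period map modulo $N$, and $V_1$ is the intersection of $N$ with the unipotent radical. The space $V_1$ is the fiber of a subvariation $\bV_1$ of $\bV_\Q$. The fibers of $\Phi_N$ are algebraic \cite{bbkt}, and $\nu_\R$ is locally constant modulo $V_1$ on each of them.

It follows that a general fiber is again a counterexample. By minimality, $\Phi_N$ is constant and $2r=\dim V_1$. Choose a complement of $\bV_1$, and let $\nu_1$ be the $\bV_1$ component of a suitable multiple of $\nu$. Its real lift is a submersion near a general point of $S$, so it takes a torsion value there. Hence some multiple of $\nu_1$ has a zero locus of dimension at least $\dim S-r>0$. This locus is algebraic \cite{bp}, and $\nu_\R$ is locally constant on it. Any algebraic curve in it carries a non-hyperelliptic null family. This contradicts Proposition~\ref{prop:curves} and proves (1).

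By (1), every positive dimensional irreducible subvariety on which $\nu$ is torsion lies in the hyperelliptic locus. So (2) follows from Theorem~\ref{thm:points}.\qed

\subsection{Proof of Corollary~\ref{cor:ample}}
The complement of the ample locus is Zariski closed and is the union of the analytic arcs on which $\nu_\R$ is constant \cite{gz1}. It contains the hyperelliptic locus, and $\nu$ fails to have maximal rank on each of its components. By Theorem~\ref{thm:large}(1), it equals the hyperelliptic locus. The Northcott property now follows from \cite[Cor.~1.2 and Rem.~1.3]{gz1}.\qed

\begin{thebibliography}{99}

\bibitem{andre} Y.~Andr\'e, {\em Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math.\ 82 (1992).

\bibitem{bbkt} B.~Bakker, Y.~Brunebarbe, B.~Klingler, J.~Tsimerman, {\em Definability of mixed period maps}, J.\ Eur.\ Math.\ Soc.\ 26 (2024).

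\bibitem{bt} B.~Bakker, J.~Tsimerman, {\em Functional transcendence of periods and the geometric Andr\'e--Grothendieck period conjecture}, Forum Math.\ Sigma 13 (2025).

\bibitem{bcfn} D.~Bl\'azquez-Sanz, G.~Casale, J.~Freitag, J.~Nagloo, {\em A differential approach to Ax--Schanuel, I}, arXiv:2102.03384.

\bibitem{bp} P.~Brosnan, G.~Pearlstein, {\em On the algebraicity of the zero locus of an admissible normal function}, Compositio Math.\ 149 (2013).

\bibitem{cinkir} Z.~Cinkir, {\em Zhang's conjecture and the effective Bogomolov conjecture over function fields}, Invent.\ Math.\ 183 (2011).

\bibitem{cp} A.~Collino, G.~P.~Pirola, {\em The Griffiths infinitesimal invariant for a curve in its Jacobian}, Duke Math.\ J.\ 78 (1995).

\bibitem{vdm} L.~van den Dries, C.~Miller, {\em On the real exponential field with restricted analytic functions}, Israel J.\ Math.\ 85 (1994).

\bibitem{gz1} Z.~Gao, S.-W.~Zhang, {\em Heights of Ceresa and Gross--Schoen cycles}, arXiv:2407.01304.

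\bibitem{gz2} Z.~Gao, S.-W.~Zhang, {\em Rank of normal functions and Betti strata}, arXiv:2601.11805.

\bibitem{hain} R.~Hain, {\em The rank of the normal functions of the Ceresa and Gross--Schoen cycles}, arXiv:2408.07809.

\bibitem{harris} B.~Harris, {\em Harmonic volumes}, Acta Math.\ 150 (1983).

\bibitem{dj} R.~de Jong, {\em N\'eron--Tate heights of cycles on jacobians}, arXiv:1610.01932.

\bibitem{djs} R.~de Jong, F.~Shokrieh, {\em Jumps in the height of the Ceresa cycle}, arXiv:2104.10060.

\bibitem{kt} M.~Kerr, S.~Tayou, {\em On the torsion locus of the Ceresa normal function}, arXiv:2406.19366.

\bibitem{kouvidakis} A.~Kouvidakis, {\em Divisors on symmetric products of curves}, Trans.\ Amer.\ Math.\ Soc.\ 337 (1993).

\bibitem{ls} J.~Laga, A.~Shnidman, {\em Vanishing criteria for Ceresa cycles}, arXiv:2406.03891.

\bibitem{lsw} N.~Looper, J.~Silverman, R.~Wilms, {\em A uniform quantitative Manin--Mumford theorem for curves over function fields}, arXiv:2101.11593.

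\bibitem{pz} G.~P.~Pirola, F.~Zucconi, {\em Variations of the Albanese morphisms}, J.\ Algebraic Geom.\ 12 (2003).

\bibitem{qz} C.~Qiu, W.~Zhang, {\em Vanishing results in Chow groups for the modified diagonal cycles}, arXiv:2209.09736.

\bibitem{suz} L.~Szpiro, E.~Ullmo, S.-W.~Zhang, {\em \'Equir\'epartition des petits points}, Invent.\ Math.\ 127 (1997).

\bibitem{vojta} P.~Vojta, {\em Mordell's conjecture over function fields}, Invent.\ Math.\ 98 (1989).

\bibitem{wilms} R.~Wilms, {\em On arithmetic intersection numbers on self-products of curves}, arXiv:1903.12159.

\bibitem{zhang93} S.-W.~Zhang, {\em Admissible pairing on a curve}, Invent.\ Math.\ 112 (1993).

\bibitem{zhang10} S.-W.~Zhang, {\em Gross--Schoen cycles and dualising sheaves}, Invent.\ Math.\ 179 (2010).

\end{thebibliography}

\end{document}
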